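\documentclass[journal]{IEEEtran}
\usepackage{amsthm}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\du}{\mathsf{u}}
\newcommand{\dv}{\mathsf{v}}
\newcommand{\dc}{\mathsf{c}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Simulated Annealing Achieves the Rate-Distortion Bound with LDGM Codes,
with an Application to Two Edge Type Wiretap Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the covering problem for sparse graph codes: given a random word,
find a codeword which could plausibly have produced it over a given channel.
Lossy compression requires solving this problem, and the existence of many
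solutions is what hides the message in a wiretap code. We prove that plain
simulated annealing solves it for Low-Density Generator-Matrix (LDGM) codes,
using a number of single bit updates which is linear in the block length. It
suffices that all check degrees are at least three and that density evolution,
started from perfect messages, converges to zero. The output is then arbitrarily
close to the posterior distribution in normalized relative entropy. For the
$p$-spin glass on a random regular hypergraph with $p\ge3$, this covers every
temperature above the dynamical transition.

We also give explicit irregular degree distributions which satisfy the condition
at every rate above capacity, for all binary memoryless symmetric channels at
once. It follows that random LDGM codes with an annealing encoder approach the
rate-distortion function of the binary symmetric source, and that multilevel
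LDGM codes do so for every discrete memoryless source. A two edge type version
approaches the secrecy capacity of degraded symmetric wiretap channels in linear
time, and also handles interference known to the transmitter.
\end{abstract}

\section{Introduction}\label{sec:intro}
In the wiretap channel of Wyner \cite{Wyn75}, Alice sends a message to Bob over
a main channel while Eve listens over a second channel. The usual solution is a
nested code \cite{ZSE02,Tha07}. The message selects a coset of a coarse code
inside a fine code, and Alice transmits a word of that coset. The fine code has
to {\it pack}, so that Bob can decode. The coarse code has to {\it cover}, so
that every coset contains words which explain what Eve has seen. In lossy
compression, and in coding against known interference, the encoder must
actually find such a word.

Rathi, Andersson, Thobaben, Kliewer, and Skoglund \cite{RATKS10} built nested
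codes for erasure wiretap channels from two edge type Low-Density Parity-Check
(LDPC) ensembles. They observed that density evolution settles the packing side,
that the secrecy side is harder to analyze, and they asked for explicit
ensembles achieving the secrecy capacity. For erasures, optimal nested ensembles
were later obtained by spatial coupling \cite{RUAS11} and by a layered design
\cite{RC21}. Covering is special in the erasure case, because it amounts to
solving linear equations, and the peeling decoder of the dual code does this
\cite{MY03}.

Beyond erasures, covering has remained the missing half of sparse graph coding.
Low-Density Generator-Matrix (LDGM) codes and their compound versions approach
the rate-distortion and binning limits under exhaustive search
\cite{WMM10,WM09}. Message passing with decimation comes close to these limits
in simulations \cite{CMZ05,WMM10,AMV15,KVNP14}, and the cavity method relates
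its performance to a dynamical phase transition \cite{AMV15}. The
rate-distortion bound can be reached efficiently by other kinds of codes, namely
polar codes \cite{KU10} and products of short codes \cite{GVW08}. Annealing has
been proposed as an encoder in \cite{JW08}, with optimality in the limit of
unbounded running time. To our knowledge, no polynomial time algorithm has been
proved to approach the rate-distortion function of the binary symmetric source
on a random sparse graph ensemble.

We show that simulated annealing does so in linear time. Our main result,
Theorem~\ref{thm:main}, applies to every bounded degree LDGM ensemble with check
degrees at least three. Run density evolution from {\it perfect} messages. If it
converges to the useless message, then $O(n)$ single bit updates produce a
sample within relative entropy $\epsilon n$ of the posterior, for any
$\epsilon>0$. Thus covering has a density evolution criterion which mirrors the
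one for decoding. In statistical physics, this criterion defines the dynamical
transition of the diluted $p$-spin model \cite{MM06}. Relaxation is known to be
slow below that temperature \cite{MS06}, and annealing is predicted to stay in
equilibrium above it. Theorem~\ref{thm:main} proves this prediction for bounded
degrees, in the sense of normalized relative entropy.

We then design degree distributions which meet the criterion at rates
arbitrarily close to capacity (Theorem~\ref{thm:design}). This gives the
rate-distortion function of the binary symmetric source
(Theorem~\ref{thm:bss}) and of every discrete memoryless source
(Theorem~\ref{thm:dms}). It also gives explicit two edge type ensembles for the
wiretap channel, with or without known interference (Theorem~\ref{thm:wiretap}).

The proof uses several earlier ideas. Relative entropy serves as a Lyapunov
function as in \cite{Hol71,Yau91}. That small entropy dissipation forces local
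equilibrium is used in \cite{Hol71,Shr23,LMRRW24}. Expansion is used to complete
a message passing argument as in \cite{BM01}. Rational degree distributions like
ours were used on the erasure channel in \cite{PS07}. The new step is to combine
local equilibrium with belief propagation started at the current state of the
annealer. This shows that the system cannot be trapped near equilibrium, and it
requires no bound on the mixing time.

In Section~\ref{sec:code} we define the codes, the encoder, and the criterion.
Section~\ref{sec:design} contains the design of the degree distributions.
Section~\ref{sec:prelim} collects three preliminary lemmas, which we use in
Section~\ref{sec:anneal} to analyze the encoder. Applications are given in
Section~\ref{sec:examples} and open problems in Section~\ref{sec:conc}.

\section{Code Construction}\label{sec:code}
Bits take the values $\pm1$, and all alphabets are finite. We write a Binary
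Memoryless Symmetric (BMS) channel as
\[
 W(y|x)=q(y)\big(1+x\,\theta(y)\big),
\]
where $q$ is the output distribution for a uniform input. Thus $|\theta|\le1$
and $\sum_yq(y)\theta(y)=0$. We call $W$ {\it positive} if
$\theta^*=\max_y|\theta(y)|<1$. The capacity $C(W)$, mutual information, and the
binary entropy function $h$ are in bits. Relative entropy $\KL$ is in nats, and
$\|\cdot\|$ denotes total variation distance. Running times count arithmetic
operations and random choices at unit cost.

\begin{definition}[LDGM Code]
Let $G$ be a simple bipartite graph with a set $V$ of variable nodes and $n$
check nodes. We write $\partial$ for neighborhoods. The information word
$\sigma\in\{\pm1\}^V$ is mapped to the codeword with bits
$\sigma_a=\prod_{i\in\partial a}\sigma_i$, one for each check node $a$. The rate
is $|V|/n$.
\end{definition}

Put $\theta_a=\theta(y_a)$. For $0\le s\le1$ define the probability distribution
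\begin{equation}\label{eq:Ps}
 P_s(\sigma,y)=2^{-|V|}\prod_aq(y_a)\,(1+s\theta_a\sigma_a).
\end{equation}
Under $P_1$, a uniform information word is encoded and sent over $W$. Under
$P_s$, each output is in addition replaced, with probability $1-s$, by an
independent sample from $q$. Under $P_0$, the word $y$ has distribution $q^n$
and is independent of $\sigma$.

\begin{definition}[Annealing Encoder]
Let $W$ be positive. Given $y$ and an integer $N$, start from a uniformly random
$\sigma$. At step $t=1,\dots,N$, choose $i\in V$ uniformly and redraw $\sigma_i$
with probabilities proportional to
\[
 \prod_{a\in\partial i}\big(1+\tfrac tN\,\theta_a\sigma_a\big).
\]
Output the final $\sigma$.
\end{definition}

The encoder passes no messages. We use the following messages only in the
analysis. Given $s$, $\sigma$, and $y$, define on each edge $(i,a)$ the numbers
$\nu_0(i,a)=\sigma_i$ and
\begin{equation}\label{eq:bp}
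 \nu_{t+1}(i,a)=\tanh\!\sum_{b\in\partial i\setminus a}\!
 \artanh\Big(s\theta_b\!\prod_{j\in\partial b\setminus i}\!\nu_t(j,b)\Big).
\end{equation}
This is Belief Propagation (BP) started at $\sigma$. If $W$ is not positive,
infinite terms may occur, but under $P_s$ they almost surely do not conflict.

Suppose that the ball of radius $2t+1$ around $a$ is a tree, and consider its
branch through $i$. Then $\nu_t(i,a)$ is the conditional mean of $\sigma_i$
under $P_s$, given the outputs in that branch and the variables of that branch
at distance $2t+1$ from $a$ \cite{RiU08}.

\begin{definition}[Admissible Graphs]
A sequence of graphs, with $n\to\infty$, is {\it admissible} if there are
constants $d$ and $\eta>0$ such that the following hold.
\begin{enumerate}
\item[(G1)] All degrees are at most $d$, all check degrees are at least three,
and $|V|\le dn$.
\item[(G2)] For each $r$, the ball of radius $r$ is a tree for all but $o(n)$
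check nodes.
\item[(G3)] Every subgraph with $v\le\eta n$ vertices has at most
$(1+d^{-4}/32)v$ edges.
\end{enumerate}
\end{definition}

Random graphs with prescribed bounded degrees satisfy (G2) and (G3), see
Appendix~\ref{app:sparse}.

\begin{definition}[Non-Reconstruction]
A sequence of graphs is {\it non-reconstructible} over $W$ if, for $s=1$,
\begin{equation}\label{eq:nonrec}
 \lim_{t\to\infty}\limsup_{n\to\infty}\frac1n\sum_{(i,a)}
 \E_{P_1}\big[\nu_t(i,a)^2\big]=0.
\end{equation}
\end{definition}

For a random ensemble, (\ref{eq:nonrec}) says that density evolution started
from perfect messages converges to the useless message.

{\it Remark:} Degrading the observations decreases the second moment of a
conditional mean. So for an admissible sequence, (\ref{eq:nonrec}) implies the
same statement under $P_s$, uniformly in $s$. For the same reason,
admissibility and (\ref{eq:nonrec}) are preserved when we delete up to half of
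the check nodes. (If this violates $|V|\le dn$, we drop the isolated variables,
which play no role.)

\section{Design of the Degree Distributions}\label{sec:design}
Fix $R,p\in(0,1]$ and a large number $B$. Set
\[
 A=\frac BR,\quad \alpha=\frac A{1+A},\quad \beta=\frac B{1+B},\quad
 d=\lceil A^2\rceil .
\]
From the edge perspective, the variable and check degree distributions are the
truncated geometric distributions
\begin{equation}\label{eq:dd}
\begin{split}
 \lambda(z)&=\frac{1-\alpha}{1-\alpha^d}\sum_{m=0}^{d-1}\alpha^mz^m,\\
 \rho(z)&=\frac{1-\beta}{1-\beta^d}\sum_{m=0}^{d-1}\beta^mz^m .
\end{split}
\end{equation}
We draw $G$ from the standard ensemble with these distributions, conditioned on
being simple. Each variable node is independently given type two with
probability $p$, and type one otherwise. An edge has the type of its variable
node. The whole graph generates the fine code, and the type two edges generate
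the coarse code.

We use the standard calculus of symmetric densities \cite[Ch.~4]{RiU08}. The
variable and check convolutions are $\circledast$ and $\boxplus$, the useless
and perfect densities are $\Delta_0$ and $\Delta_\infty$, and $\dc$ is the
density of $W$. The capacity $I(\cdot)$ of a density is a linear functional
which satisfies the duality rule
\begin{equation}\label{eq:dual}
 I(\du\circledast\dv)+I(\du\boxplus\dv)=I(\du)+I(\dv).
\end{equation}
In particular, $I$ is subadditive under $\circledast$. Let $m(\du)$ be the
second moment of the conditional mean of a bit observed through $\du$. It is
multiplicative under $\boxplus$, and
\begin{equation}\label{eq:Im}
 I\le m\le2I,\qquad 1-I\le\sqrt{1-m}.
\end{equation}
The Bhattacharyya parameter is at most $\sqrt{1-m}$.

Density evolution for the coarse code is
\begin{equation}\label{eq:de}
 \dv=\dc\boxplus\rho^{\boxplus}\big(p\du+(1-p)\Delta_\infty\big),\qquad
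 \du\leftarrow\lambda^{\circledast}(\dv).
\end{equation}
For the fine code we take $p=1$ in (\ref{eq:de}). Started from $\Delta_0$ or
from $\Delta_\infty$, the recursion is monotone with respect to degradation and
converges to a fixed point. The next lemma shows that all fixed points lie
close to a line which depends on the channel only through its capacity.

\begin{lem}\label{lem:line}
Every fixed point $(\du,\dv)$ of (\ref{eq:de}) satisfies
\[
 \big|C(W)-I(\dv)-pR\,I(\du)\big|\le\frac{2\alpha^d}{1-\alpha^d}.
\]
The right side tends to zero as $B\to\infty$.
\end{lem}
\begin{IEEEproof}
Put $e=(1-\alpha)\alpha^d/(1-\alpha^d)$. Then
\[
 \lambda(z)=1-\alpha+\alpha z\lambda(z)+e(1-z^d).
\]
The same identity holds for $\rho$, with $\beta$ and
$e'=(1-\beta)\beta^d/(1-\beta^d)$. Substitute the fixed point and apply $I$. We
obtain
\begin{align*}
 I(\du)&=\alpha I(\du\circledast\dv)+r,\\
 I(\dv)&=(1-\beta)C(W)+\beta(1-p)I(\dv)\\
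 &\quad+\beta p\,I(\du\boxplus\dv)+r',
\end{align*}
with $|r|\le e$ and $|r'|\le e'$. These equations can be written as
\begin{align*}
 I(\du\circledast\dv)-I(\du)&=I(\du)/A-r/\alpha,\\
 C(W)-I(\dv)&=pB\big(I(\dv)-I(\du\boxplus\dv)\big)-\frac{r'}{1-\beta}.
\end{align*}
By (\ref{eq:dual}), the left side of the first line equals the bracket in the
second. The total error is at most $Be/\alpha+e'/(1-\beta)$. Each of these terms
is at most $\alpha^d/(1-\alpha^d)$, because $R\le1$ and $\beta\le\alpha$.
Finally, $\alpha^d\le\exp(-A^2/(1+A))$.
\end{IEEEproof}

In the following theorem, ``typical'' means that there are sets of graphs, of
probability tending to one, such that every sequence chosen from these sets has
the stated properties.

\begin{thm}\label{thm:design}
Let $R,p\in(0,1]$ and $0<\delta\le1/2$. For all sufficiently large $B$, typical
graphs of the ensemble have the following properties.
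\begin{enumerate}
\item The numbers of variable nodes and of type two variable nodes are within
$\delta n$ of $Rn$ and $pRn$, respectively.
\item There is a set of at least $(1-\delta)n$ {\it active} check nodes such
that the subgraph $G^\circ$, formed by them and the type two variable nodes, is
admissible. It is non-reconstructible over every BMS channel with
$C(W)\le pR-\delta$.
\item Over every BMS channel with $C(W)\ge R+\delta$, a bounded number of BP
iterations on $G$ recovers all but $\delta n$ information bits, with probability
tending to one.
\end{enumerate}
\end{thm}
\begin{IEEEproof}
For typical graphs, the empirical distribution of the neighborhoods of each
fixed radius converges to that of the tree ensemble \cite{RiU08}. So we may use
density evolution. Take $B$ so large that the error in Lemma~\ref{lem:line} is
at most $\gamma=\delta/2$ and $\beta^d\le1/2$.

1) As $B\to\infty$, we have $\int_0^1\lambda=(1+o(1))(\ln A)/A$ and
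$\int_0^1\rho=(1+o(1))(\ln B)/B$. Their ratio is the rate, and it tends to $R$.
The fraction of nodes of degree at most $M$ is $O(\ln M/\ln B)$ on both sides.
It therefore tends to zero for each fixed $M$.

2) Choose $k\ge2$, independent of $B$, such that
\begin{equation}\label{eq:k}
 4(1-\gamma^2)^{k-1}<pR\gamma^2.
\end{equation}
Call a check node active if it has more than $k$ type two neighbors. By the last
observation in 1), the fraction of active nodes tends to one as $B\to\infty$.
The graph $G^\circ$ satisfies (G1), and it inherits (G2) and (G3) from $G$.

Density evolution on $G^\circ$ is (\ref{eq:de}) with the messages of the
inactive nodes replaced by $\Delta_0$. Start it from $\Delta_\infty$, let
$(\du',\dv')$ be its limit, and put $w=m(\du')$. By induction, $\du'$ is
degraded with respect to the limit $\du$ of (\ref{eq:de}) from the same start.
Lemma~\ref{lem:line} gives
\[
 I(\du')\le I(\du)\le\frac{C(W)+\gamma}{pR}\le1-\gamma.
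\]
Hence $w\le1-\gamma^2$ by (\ref{eq:Im}).

Thinning a geometric variable of mean $B$ with probability $p$ gives a geometric
variable of mean $pB$. So, after truncation, the check node at the end of an
edge has exactly $j$ further type two edges with probability at most $2/(pB)$,
for each $j$. The variable node at the end of an edge has on average at most $A$
further edges. By (\ref{eq:Im}) and subadditivity,
\[
 w\le2A\,I(\dv')\le\frac{4A}{pB}\sum_{j\ge k}w^j
 \le\frac{4(1-\gamma^2)^{k-1}}{pR\gamma^2}\,w.
\]
Now (\ref{eq:k}) forces $w=0$, which is (\ref{eq:nonrec}).

3) Start (\ref{eq:de}), with $p=1$, from $\Delta_0$. By Lemma~\ref{lem:line},
the limit satisfies $I(\dv)\ge C(W)-R-\gamma\ge\gamma$. A variable node of
degree $j$ therefore has limiting error probability at most $(1-\gamma)^{j/2}$.
The average of this bound over the nodes tends to zero as $B\to\infty$. For
large $B$ and a suitable fixed number of iterations, the expected number of
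errors is thus at most $\delta n/2$. Each output affects a bounded number of
decisions, so McDiarmid's inequality completes the proof. Ties are broken at
random, which makes the error distribution independent of the codeword.
\end{IEEEproof}

\section{Preliminary Results for the Analysis of Annealing}\label{sec:prelim}
Throughout this section and the next, the graphs are admissible and $W$ is
positive.

\subsection{Weak Messages Die Out}
We first show that the zero message attracts every nearby message
configuration, even one chosen by an adversary. This is where we need check
degrees of at least three.

We say that a pair of edges $(j,b),(j',b)$ {\it feeds} the edge $(i,a)$ if
$b\in\partial i\setminus a$ and $j,j'$ are distinct elements of
$\partial b\setminus i$. A set of edges {\it supports} an edge if it contains a
pair which feeds that edge. The pairs at one check node feed at most $d^2$ edges
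in total.

\begin{lem}\label{lem:support}
Let $c=d^{-4}/8$. A set $\cS$ of at most $\eta n/2$ edges supports at most
$(1-c)|\cS|$ of its own elements.
\end{lem}
\begin{IEEEproof}
Let $\cS_1$ be the set of supported elements, and suppose that
$|\cS\setminus\cS_1|<c|\cS|$. For each $e\in\cS_1$, fix a pair in $\cS$ which
feeds $e$, and let $b(e)$ be the check node of this pair. Let
$\mathcal P\subseteq\cS$ be the union of these pairs. Then
$|\mathcal P|\ge|\cS_1|/d^2\ge|\cS|/(2d^2)$.

Let $F$ be the subgraph formed by the edges of $\mathcal P$, together with the
edge $(i,b(e))$ for every $e=(i,a)\in\mathcal P\cap\cS_1$. Every vertex of $F$
lies on an edge of $\mathcal P$, so $F$ has $v\le2|\cS|\le\eta n$ vertices.

Every check node of $F$ has degree at least two in $F$. The nodes $b(e)$ with
$e\in\mathcal P\cap\cS_1$ have degree at least three. Their number is at least
\[
 \frac{|\mathcal P\cap\cS_1|}{d^2}
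 \ge\frac1{d^2}\Big(\frac1{2d^2}-c\Big)|\cS|\ge3c|\cS|.
\]
A variable node on an edge of $\mathcal P\cap\cS_1$ has degree at least two.
Hence fewer than $c|\cS|$ vertices have degree one.

The sum of $(\text{degree}-2)$ over $F$ is therefore at least $2c|\cS|$. So $F$
has at least $v+c|\cS|\ge(1+c/2)v$ edges, contrary to (G3).
\end{IEEEproof}

\begin{lem}\label{lem:collapse}
There are constants $\zeta,\eta'>0$, depending only on $d$ and $\eta$, with the
following property. For each $\epsilon>0$ there is $\tau$ such that, for all
$n,s,\sigma,y,t$, if at most $\eta'n$ edges have $|\nu_t(e)|>\zeta$, then
\[
 \sum_e|\nu_{t+\tau}(e)|\le\epsilon n.
\]
\end{lem}
\begin{IEEEproof}
Put $z_t(e)=d|\nu_t(e)|\in[0,d]$. We have
$|\tanh\sum_b\artanh x_b|\le\sum_b|x_b|$. In (\ref{eq:bp}), keep the largest
term, and keep two of the factors in its product. This shows that either
$z_{t+1}(e)=0$, or
\begin{equation}\label{eq:square}
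 z_{t+1}(e)\le z_t(g)\,z_t(g')
\end{equation}
for some pair $g,g'$ which feeds $e$.

Choose $\ell\ge1$ with $(1-c)^\ell/c\le1/(2d^2)$. Set
\[
 \zeta=d^{-2\ell-1},\qquad \eta'=\frac{\eta}{2(\ell+1)d^{2\ell}},
\]
and let $L_t=\{e:z_t(e)>d^{-2\ell}\}$. We claim that $|L_t|\le\eta'n$ implies
\begin{equation}\label{eq:halve}
 |L_{t+\ell+1}|\le|L_t|/2.
\end{equation}

For $0\le u\le\ell$, let $\cS_u=\{e:z_{t+u}(e)>d^{u-2\ell}\}$, so that
$\cS_0=L_t$. By (\ref{eq:square}) and $z\le d$, the set $\cS_u$ supports every
element of $\cS_{u+1}$. In particular $|\cS_u|\le d^{2u}|L_t|$.

The unions $\mathcal T_u=\cS_u\cup\dots\cup\cS_\ell$ thus have at most
$\eta n/2$ elements. Moreover, $\mathcal T_u$ supports every element of its
subset $\mathcal T_{u+1}$. Lemma~\ref{lem:support} gives
$|\mathcal T_{u+1}|\le(1-c)|\mathcal T_u|$. Since
$|\mathcal T_0|\le|L_t|+|\mathcal T_1|$, we get $|\mathcal T_0|\le|L_t|/c$ and
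\[
 |\cS_\ell|\le(1-c)^\ell|L_t|/c\le|L_t|/(2d^2).
\]
If $e\in L_{t+\ell+1}$, one of the two factors in (\ref{eq:square}) exceeds
$d^{-\ell}$, so one of the two feeding edges lies in $\cS_\ell$. This proves
(\ref{eq:halve}).

Apply (\ref{eq:halve}) $j$ times, and then run $u$ more iterations. By
(\ref{eq:square}), all but $d^{2u}2^{-j}\eta'n$ edges then have
$z\le d^{-2\ell2^u}$. There are at most $dn$ edges. The lemma follows by taking
first $u$ and then $j$ large.
\end{IEEEproof}

\subsection{Small Dissipation Implies Local Equilibrium}
Fix $s$. For $\Lambda\subseteq V$, let $\Pi_\Lambda$ be the Markov kernel which
redraws $\sigma_\Lambda$ from its conditional distribution under $P_s$, given
$y$ and the other variables. Write $\Pi_i$ for $\Pi_{\{i\}}$. For a distribution
$Q$ of $(\sigma,y)$, define
\[
 J_i=\KL(Q\,\|\,Q\Pi_i),\qquad J=\frac1{|V|}\sum_iJ_i.
\]
By the chain rule, $\KL(Q\Pi_i\|P_s)=\KL(Q\|P_s)-J_i$. By convexity, an update
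at a uniformly chosen node turns $Q$ into a distribution $Q'$ with
\begin{equation}\label{eq:diss}
 \KL(Q'\|P_s)\le\KL(Q\|P_s)-J.
\end{equation}

\begin{lem}\label{lem:local}
Let $\omega=\frac12\big(\frac{1-\theta^*}2\big)^d$. For all $s$, $Q$, and
$\Lambda$,
\[
 \|Q-Q\Pi_\Lambda\|\le\omega^{-|\Lambda|}\sum_{i\in\Lambda}\sqrt{J_i}.
\]
\end{lem}
\begin{IEEEproof}
Let $\Gamma$ be the product of the kernels $\Pi_i$, $i\in\Lambda$, in a fixed
order. Markov kernels contract total variation. By telescoping and Pinsker's
inequality,
\[
 \|Q-Q\Gamma\|\le\sum_{i\in\Lambda}\|Q-Q\Pi_i\|\le\sum_{i\in\Lambda}\sqrt{J_i}.
\]
Each single update gives both values probability at least $\omega$. Hence
$\Gamma=\omega'\Pi_\Lambda+(1-\omega')\Gamma'$, where $\omega'=\omega^{|\Lambda|}$
and $\Gamma'$ is a Markov kernel.

Put $\mu=Q-Q\Pi_\Lambda$. Since $\mu\Pi_\Lambda=0$ and
$\Pi_\Lambda\Gamma=\Pi_\Lambda$, we have
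$Q\Gamma-Q\Pi_\Lambda=(1-\omega')\mu\Gamma'$. Therefore
$\|\mu\|\le\|Q-Q\Gamma\|+(1-\omega')\|\mu\|$, which proves the lemma.
\end{IEEEproof}

\section{Annealing up to the Reconstruction Threshold}\label{sec:anneal}
Raising $s$ changes $\KL(Q\|P_s)$ at a speed given by the mean of
\[
 \Phi_s=\frac{\partial}{\partial s}\ln P_s=\sum_a\phi_a,\qquad
 \phi_a=\frac{\theta_a\sigma_a}{1+s\theta_a\sigma_a}.
\]
Note that $|\phi_a|\le M$, where $M=1/(1-\theta^*)$. The next lemma bounds this
speed for an arbitrary $Q$. It is essential that the bound is linear in the
relative entropy, with a coefficient which does not depend on the accuracy
$\epsilon$.

\begin{lem}\label{lem:work}
Suppose that the graphs are non-reconstructible over $W$. There is a constant
$K_1$ with the following property. For each $\epsilon>0$ there is $K_2$ such
that, for all large $n$, all $s\in[0,1]$, and all $Q$,
\begin{equation}\label{eq:work}
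 |\E_Q\Phi_s|\le\epsilon n+K_1\KL(Q\|P_s)+K_2\,n\sqrt J.
\end{equation}
\end{lem}
\begin{IEEEproof}
We first fix $K_1$. Let $X_t$ be the number of edges with $|\nu_t(e)|>\zeta$.
By (\ref{eq:nonrec}), the remark following it, and Markov's inequality, there
is $t_0$ such that $\E_{P_s}X_{t_0}\le\eta'n/2$ for all large $n$ and all $s$.

Under $P_s$, we can generate each $y_a$ from $\sigma_a$ and an independent
random seed. Then $X_{t_0}$ is a function of at most $(d+1)n$ independent
variables, each of which can change it by at most a constant depending on $d$
and $t_0$. By McDiarmid's inequality, the event
$\mathcal B=\{X_{t_0}>\eta'n\}$ satisfies $P_s(\mathcal B)\le e^{-\kappa n}$,
with $\kappa>0$ independent of $s$ and $n$. The data processing inequality,
applied to the indicator of $\mathcal B$, gives
\begin{equation}\label{eq:QB}
 Q(\mathcal B)\le\frac{\KL(Q\|P_s)+\ln2}{\kappa n}.
\end{equation}
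We set $K_1=M/\kappa$.

Now let $\epsilon>0$. By Lemma~\ref{lem:collapse}, there is $t\ge t_0$ such that
\begin{equation}\label{eq:small}
 \sum_e|\nu_t(e)|\le\frac{\epsilon n}{2M}\quad\text{outside }\mathcal B.
\end{equation}
Consider a check node $a$ whose ball of radius $2t+1$ is a tree. Let $\Lambda_a$
be the set of variable nodes within distance $2t-1$ of $a$, and put
$\xi_a=\prod_{i\in\partial a}\nu_t(i,a)$.

Condition on $y$ and on the variables outside $\Lambda_a$. If the factor of $a$
is removed from (\ref{eq:Ps}), the variables in $\partial a$ are independent
with means $\nu_t(i,a)$. So with that factor present, $\sigma_a$ takes the value
$x$ with probability
\[
 \frac{(1+x\xi_a)(1+s\theta_ax)}{2(1+s\theta_a\xi_a)}.
\]
The conditional mean of $\phi_a$ is thus $\theta_a\xi_a/(1+s\theta_a\xi_a)$,
which is at most $M|\xi_a|$ in absolute value. It follows that
\begin{equation}\label{eq:phia}
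 |\E_Q\phi_a|\le M\,\E_Q|\xi_a|+2M\|Q-Q\Pi_{\Lambda_a}\|.
\end{equation}

We sum (\ref{eq:phia}) over these nodes $a$. Each $|\xi_a|$ is at most one, and
at most $|\nu_t(i,a)|$ for any $i\in\partial a$. By (\ref{eq:small}) and
(\ref{eq:QB}), the first terms contribute at most
\[
 \frac{\epsilon n}2+MnQ(\mathcal B)
 \le\frac{\epsilon n}2+K_1\big(\KL(Q\|P_s)+\ln2\big).
\]
The sets $\Lambda_a$ have bounded size, and each variable node lies in a bounded
number of them. By Lemma~\ref{lem:local}, the second terms contribute at most a
constant, depending on $t$, times
\[
 \sum_i\sqrt{J_i}\le|V|\sqrt J\le dn\sqrt J.
\]
By (G2), the remaining check nodes contribute $o(n)$. This proves
(\ref{eq:work}).
\end{IEEEproof}

We can now prove the main result. It allows the input to deviate from $q^n$,
which we need for multilevel codes.

\begin{thm}\label{thm:main}
Let $W$ be a positive BMS channel, and consider an admissible sequence of graphs
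which is non-reconstructible over $W$. There is a constant $K$ such that, for
every $\epsilon>0$, there is $T$ with the following property for all large $n$.
Run the annealing encoder for $N\ge Tn$ steps on an input $y$ with any
distribution $\mu$. Then the joint distribution $Q$ of its output and its input
satisfies
\[
 \KL(Q\|P_1)\le K\cdot\KL(\mu\|q^n)+\epsilon n.
\]
In particular, if $y$ is i.i.d.\ with distribution $q$, then
\[
 \E_y\,\KL\big(Q(\cdot|y)\,\|\,P_1(\cdot|y)\big)\le\epsilon n.
\]
\end{thm}
\begin{IEEEproof}
Let $Q_t$ be the distribution of $(\sigma,y)$ after $t$ steps, and put
$k_t=\KL(Q_t\|P_{t/N})$. Then $k_0=\KL(\mu\|q^n)$.

Fix $t<N$, and let $s=(t+1)/N$ and $\tilde k=\KL(Q_t\|P_s)$. Since $\ln P_s$ is
concave in $s$, we have $\ln P_{s-1/N}\le\ln P_s-\Phi_s/N$. Therefore
\[
 \tilde k\le k_t+\frac{|\E_{Q_t}\Phi_s|}N\le k_t+\frac{Mn}N .
\]
Apply Lemma~\ref{lem:work}, with an accuracy $\epsilon'$, to the middle
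expression. Then apply (\ref{eq:diss}) to step $t+1$. With $J$ computed for
$Q_t$ and $s$, we obtain
\[
 k_{t+1}\le k_t+\frac{\epsilon'n+K_1\tilde k}N+\frac{K_2n}N\sqrt J-J.
\]
For every $J\ge0$, the last two terms add up to at most $K_2^2n^2/(4N^2)$. Hence
\[
 k_{t+1}\le\Big(1+\frac{K_1}N\Big)k_t+\frac{\epsilon'n}N
 +\frac{K_1Mn}{N^2}+\frac{K_2^2n^2}{4N^2}.
\]
Iterating this inequality and using $N\ge Tn$ gives
\[
 k_N\le e^{K_1}\Big(k_0+\epsilon'n+\frac{K_1M}T+\frac{K_2^2\,n}{4T}\Big).
\]
Take $K=e^{K_1}$. Since $K_1$ does not depend on $\epsilon'$, we may choose
$\epsilon'=\epsilon/(2K)$, and then take $T$ large. The last assertion follows
from the chain rule.
\end{IEEEproof}

{\it Remark:} Suppose that $f_1,\dots,f_n$ take values in $[0,1]$ and are
independent under a distribution $P$. Hoeffding's lemma and the variational
formula for relative entropy give
\begin{equation}\label{eq:transfer}
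 \Big|\E_Q\sum_af_a-\E_P\sum_af_a\Big|\le\sqrt{n\,\KL(Q\|P)/2}.
\end{equation}
This converts Theorem~\ref{thm:main} into statements about distortion.

\section{Applications and Examples}\label{sec:examples}
\begin{example}
Consider a random regular graph whose check degree is at least three. Let the
$y_a$ be independent uniform signs, and let $\theta(y)=y\tanh b$. Then
$P_1(\sigma|y)\propto\exp(b\sum_ay_a\sigma_a)$ is the Gibbs measure of the
diluted $p$-spin glass at inverse temperature $b$. The dynamical threshold
$b_d$ is the supremum of the $b$ for which (\ref{eq:nonrec}) holds
\cite{MM06,MS06}. For every $b<b_d$, Theorem~\ref{thm:main} shows that $O(n)$
steps of annealing come within expected relative entropy $\epsilon n$ of the
Gibbs measure. By (\ref{eq:transfer}), they also reach the equilibrium energy
$-\tanh b$ per check node, to any prescribed accuracy.
\end{example}

\subsection{Lossy Compression}
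\begin{thm}\label{thm:bss}
Let $0<D<1/2$ and $\epsilon>0$. There are $R$, $B$, and $T$ such that a typical
code of the ensemble (\ref{eq:dd}) has rate at most $1-h(D)+\epsilon$, and $Tn$
steps of annealing encode a uniform binary source with expected Hamming
distortion at most $D+\epsilon$ per bit.
\end{thm}
\begin{IEEEproof}
Let $W$ be the binary symmetric channel BSC($D$), for which $q$ is uniform.
Apply Theorem~\ref{thm:design} with $p=1$, a small $\delta\le\epsilon/2$, and
$R=1-h(D)+\delta$. Run the encoder on $G^\circ$, ignoring the source bits at the
inactive check nodes.

Under $P_1$, the events $\sigma_a\ne y_a$ are independent and have probability
$D$. By Theorem~\ref{thm:main} and (\ref{eq:transfer}), the expected distortion
at the active nodes is at most $(D+\epsilon/2)n$ for large $T$. The other nodes
contribute at most $\delta n$.
\end{IEEEproof}

The same encoder handles general sources if we apply it once for each bit of a
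binary description of the reconstruction symbol.

\begin{thm}\label{thm:dms}
Consider a discrete memoryless source with a bounded distortion measure and
rate-distortion function $R(D)$. For every feasible $D$ and every $\epsilon>0$,
there are codes of rate at most $R(D)+\epsilon$ and expected distortion at most
$D+\epsilon$ of the following form. The reconstruction is a symbolwise function
of a bounded number of words, each from a coset of a bounded degree LDGM code.
The encoder runs annealing once on each of these codes, and takes time $O(n)$.
\end{thm}
\begin{IEEEproof}
See Appendix~\ref{app:dms}.
\end{IEEEproof}

\subsection{The Wiretap Channel}
We consider a wiretap channel with interference known to the transmitter, as in
\cite{CV08}. Alice knows a uniformly random word $w\in\{\pm1\}^n$. She sends a
word $x$ whose expected number of entries $-1$ is at most $Dn$, where
$0<D\le1/2$. Bob and Eve observe the bits $x_aw_a$ through BMS channels $W_m$
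and $W_w$, which need not be positive. We denote the message by $S$ and the
observation of Eve by $Z$.

\begin{thm}\label{thm:wiretap}
Suppose that
\[
 R_s=C(W_m)-\max\{C(W_w),\,1-h(D)\}>0.
\]
For every $\epsilon>0$, typical codes from a two edge type ensemble
(\ref{eq:dd}), combined with a high rate outer code, achieve rate at least
$R_s-\epsilon$. The block error probability of Bob tends to zero, and
$I(S;Z)\le\epsilon n$ for every distribution of $S$. Encoding and decoding take
time $O(n)$.
\end{thm}
\begin{IEEEproof}
We may assume that $\epsilon<R_s$. Choose $D'<D$ with
$h(D')\ge h(D)-\epsilon/4$. Take binary outer codes of rate at least
$1-\epsilon/4$ which can be encoded, and decoded from a fixed positive fraction
of errors, in linear time \cite{Spi96,GI05}. Then choose a sufficiently small
$\delta$, and apply Theorem~\ref{thm:design} with
\begin{align*}
 R&=C(W_m)-\delta,\\
 pR&=\max\{C(W_w),1-h(D')\}+\delta.
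\end{align*}
Alice writes the outer codeword of $S$ on the type one variable nodes. There are
at least $(R_s-\epsilon/4-4\delta)n$ of them, which gives the stated rate.

{\it Encoding.} Let $c_a$ and $\sigma_a$ be the products of the type one and
type two bits adjacent to $a$. Given $S$, the signs $y_a=w_ac_a$ are independent
and uniform. Alice chooses the type two bits by annealing on $G^\circ$, with
input $y$ and channel BSC($D'$). She sends $x_a=y_a\sigma_a$. As in
Theorem~\ref{thm:bss}, the expected cost is at most $(D'+2\delta)n\le Dn$ for
large $T$.

{\it Reliability.} The channel input $x_aw_a=c_a\sigma_a$ is a codeword of $G$.
By part 3) of Theorem~\ref{thm:design}, BP leaves at most $\delta n$ errors with
probability tending to one. The outer code corrects them.

{\it Secrecy.} Fix signs $g_i$ on the type two nodes. The map
$\sigma_i\mapsto g_i\sigma_i$, $y_a\mapsto y_a\prod_{i\in\partial a}g_i$ on
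$G^\circ$ preserves the initial distribution of the encoder and commutes with
every update. So, given $S$, the type two bits are exactly uniform.

Let $Z^\circ$ be the outputs of Eve at the active nodes. The other outputs carry
at most one bit each. The chain rule and data processing give
\begin{align*}
 I(S;Z)&\le\delta n+H(Z^\circ)-H(Z^\circ|S)\\
 &\le\delta n+\sum_{a\text{ active}}I\big(c_a\sigma_a;S,Z^\circ_{\sim a}\big),
\end{align*}
where $Z^\circ_{\sim a}$ omits position $a$. Given $S$, the symmetry of $W_w$
lets us remove the signs $c_a$. The pair $(\sigma,Z^\circ)$ then has the
distribution $P_1$ for $W_w$ on $G^\circ$.

Suppose that the ball of radius $2t+1$ around $a$ in $G^\circ$ is a tree. If we
also reveal the variables on its boundary, the conditional mean of $\sigma_a$
becomes $\prod_{i\in\partial a}\nu_t(i,a)$. By (\ref{eq:Im}), the term for $a$
is at most $\E[\nu_t(i,a)^2]$ for any $i\in\partial a$. Since $G^\circ$ is
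non-reconstructible over $W_w$, the sum is $o(n)$.
\end{IEEEproof}

\begin{example}
Let $W_w$ be degraded with respect to $W_m$, and let $C(W_w)\ge1-h(D)$. Then
$R_s=C(W_m)-C(W_w)$. This is the secrecy capacity even without interference and
cost \cite{Wyn75}, so it is optimal. In the absence of interference and cost,
Alice simply draws the type two bits uniformly. For erasure channels,
(\ref{eq:dd}) is thus an explicit two edge type sequence of the kind sought in
\cite{RATKS10}, in generator matrix form.
\end{example}

\begin{example}
Let $W_m$ be a BSC($p_m$), and suppose that $C(W_w)\le1-h(D)$ and
$D\ge1-2^{-h(p_m)}$. Then $R_s=h(D)-h(p_m)$. This is the capacity of the binary
dirty paper channel even without a secrecy requirement \cite{BCW03}, so it is
again optimal.
\end{example}

\section{Conclusion}\label{sec:conc}
We have shown that covering with sparse graph codes is governed by density
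evolution started from perfect messages. Whenever this recursion converges to
zero, simulated annealing samples the posterior in linear time. Geometric degree
distributions bring the condition arbitrarily close to the Shannon limit, and a
random coloring of their variable nodes gives good nested codes.

Several questions remain open. Our degrees grow at least exponentially in the
inverse gap to the limit, and the constant $T$ given by the proof is very large.
Theorem~\ref{thm:main} also applies to spatially coupled graphs whenever they
satisfy its hypotheses, and this may lead to smaller degrees. Our guarantees are
normalized by the block length, so we obtain neither sampling in total variation
nor strong secrecy. We have not proved that annealing fails beyond the
reconstruction threshold, and we have not analyzed BP guided decimation.
Finally, Lemma~\ref{lem:collapse} uses that the zero message has no linear
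response. An analogue for check degree two would be a step toward the same
theorem for graph coloring and other constraint satisfaction problems.

\appendices
\section{Admissibility of Random Graphs}\label{app:sparse}
Consider the configuration model with prescribed degrees between $1$ and $d$.
The expected number of cycles of each fixed length is bounded, which gives (G2)
\cite{RiU08}. The graph is simple with probability bounded away from zero, so we
may ignore the conditioning.

Put $\epsilon_0=d^{-4}/32$. A fixed set of $v\le n/(4d)$ vertices has at most
$dv$ sockets on each side, and the graph has at least $n$ edges. The probability
that the set spans at least $j=\lceil(1+\epsilon_0)v\rceil$ edges is therefore
at most
\[
 \binom{dv}{j}\Big(\frac{dv}{n-j}\Big)^j
 \le2^{dv}\Big(\frac{2dv}n\Big)^{(1+\epsilon_0)v}.
\]
There are at most $(e(d+1)n/v)^v$ such sets. The expected number of violating
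sets of size $v$ is thus at most $[K_d(v/n)^{\epsilon_0}]^v$, where $K_d$
depends only on $d$. Choose $\eta\le1/(4d)$ with $K_d\eta^{\epsilon_0}\le1/2$.
The sum over $1\le v\le\eta n$ then tends to zero by dominated convergence,
which proves (G3).

\section{Proof of Theorem \ref{thm:dms}}\label{app:dms}
We may assume that the distortion takes values in $[0,1]$ and that every source
letter has positive probability. Let $Y$ be a source symbol, and let $\hat Y$ be
the output of an optimal test channel.

By changing $\hat Y$ with probability at most $\epsilon/4$, using only
independent randomness, we can give it a dyadic distribution. This is the
distribution of $f(U)$ for some map $f$ and a uniform $U\in\{\pm1\}^L$. Draw $U$
uniformly from the preimage of $\hat Y$. Then, with probability $\epsilon/4$,
replace $U$ by an independent uniform word. The resulting distribution of
$(Y,U)$ is strictly positive, and $U$ is uniform. We have $I(Y;U)\le R(D)$, and
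the expected distortion of $f(U)$ is at most $D+\epsilon/2$.

For $1\le l\le L$, let $W_l$ be the channel with input $x$ and output
$(Y,U_1,\dots,U_{l-1},xU_l)$. It is a positive BMS channel, and
\[
 C(W_l)=1-H(U_l|Y,U_{<l})=I(U_l;Y|U_{<l}).
\]
These capacities add up to $I(Y;U)$. For a uniform input, the output of $W_l$
consists of $(Y,U_{<l})$ and an independent uniform sign.

Apply Theorem~\ref{thm:design} with $p=1$ and $R=C(W_l)+\delta$, at block length
$\lceil n/(1-\delta)\rceil$, and keep exactly $n$ active check nodes. This gives
admissible graphs $G_l$ which are non-reconstructible over $W_l$. For small
$\delta$ and large $n$, their total rate is at most $R(D)+\epsilon$.

Let $g_{l,a}$ be independent uniform signs, known to the encoder and the
decoder. At level $l$, the encoder anneals on $G_l$ with the inputs
$(Y_a,U_{<l,a},g_{l,a})$. It stores the resulting information word $\sigma$ and
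sets $U_{l,a}=\sigma_ag_{l,a}$. The decoder can compute every $U_{l,a}$, and it
outputs $f(U_{1,a},\dots,U_{L,a})$ at position $a$.

Let $k_l$ be the relative entropy of the sequence $(Y_a,U_{\le l,a})_a$ with
respect to $n$ independent copies of $(Y,U_{\le l})$. Then $k_0=0$. Under the
distribution $P_1$ of level $l$, this sequence is exactly i.i.d.\ with the
target distribution. So Theorem~\ref{thm:main} and data processing give
\[
 k_l\le K^{(l)}k_{l-1}+\epsilon'n,
\]
where the constants $K^{(l)}$ do not depend on $\epsilon'$. For small
$\epsilon'$ we get $k_L\le\epsilon^2n/2$. By (\ref{eq:transfer}), the expected
distortion is at most $D+\epsilon$. Some fixed choice of the signs $g_{l,a}$
does at least as well, and this choice defines the cosets.

\begin{thebibliography}{99}
\bibitem{Wyn75} A.~D. Wyner, ``The wire-tap channel,'' {\it Bell Syst. Tech.
J.}, vol.~54, 1975.
\bibitem{ZSE02} R.~Zamir, S.~Shamai, and U.~Erez, ``Nested linear/lattice codes
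for structured multiterminal binning,'' {\it IEEE Trans. Inf. Theory}, vol.~48,
2002.
\bibitem{Tha07} A.~Thangaraj, S.~Dihidar, A.~R. Calderbank, S.~W. McLaughlin,
and J.-M. Merolla, ``Applications of LDPC codes to the wiretap channel,'' {\it
IEEE Trans. Inf. Theory}, vol.~53, 2007.
\bibitem{RATKS10} V.~Rathi, M.~Andersson, R.~Thobaben, J.~Kliewer, and
M.~Skoglund, ``Performance analysis and design of two edge type LDPC codes for
the BEC wiretap channel,'' arXiv:1009.4610, 2010.
\bibitem{RUAS11} V.~Rathi, R.~Urbanke, M.~Andersson, and M.~Skoglund,
``Rate-equivocation optimal spatially coupled LDPC codes for the BEC wiretap
channel,'' arXiv:1010.1669, 2010.
\bibitem{RC21} E.~Ram and Y.~Cassuto, ``Design of bilayer and multi-layer LDPC
ensembles from individual degree distributions,'' {\it IEEE Trans. Inf. Theory},
vol.~67, 2021.
\bibitem{MY03} E.~Martinian and J.~S. Yedidia, ``Iterative quantization using
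codes on graphs,'' in {\it Proc. Allerton Conf.}, 2003.
\bibitem{WMM10} M.~J. Wainwright, E.~Maneva, and E.~Martinian, ``Lossy source
compression using low-density generator matrix codes: Analysis and algorithms,''
{\it IEEE Trans. Inf. Theory}, vol.~56, 2010.
\bibitem{WM09} M.~J. Wainwright and E.~Martinian, ``Low-density graph codes that
are optimal for binning and coding with side information,'' {\it IEEE Trans.
Inf. Theory}, vol.~55, 2009.
\bibitem{CMZ05} S.~Ciliberti, M.~M\'ezard, and R.~Zecchina, ``Lossy data
compression with random gates,'' {\it Phys. Rev. Lett.}, vol.~95, 2005.
\bibitem{AMV15} V.~Aref, N.~Macris, and M.~Vuffray, ``Approaching the
rate-distortion limit with spatial coupling, belief propagation, and
decimation,'' {\it IEEE Trans. Inf. Theory}, vol.~61, 2015.
\bibitem{KVNP14} S.~Kumar, A.~Vem, K.~Narayanan, and H.~D. Pfister,
``Spatially-coupled codes for side-information problems,'' in {\it Proc. IEEE
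ISIT}, 2014.
\bibitem{KU10} S.~B. Korada and R.~Urbanke, ``Polar codes are optimal for lossy
source coding,'' {\it IEEE Trans. Inf. Theory}, vol.~56, 2010.
\bibitem{GVW08} A.~Gupta, S.~Verd\'u, and T.~Weissman, ``Rate-distortion in
near-linear time,'' in {\it Proc. IEEE ISIT}, 2008.
\bibitem{JW08} S.~Jalali and T.~Weissman, ``Rate-distortion via Markov chain
Monte Carlo,'' in {\it Proc. IEEE ISIT}, 2008.
\bibitem{MM06} M.~M\'ezard and A.~Montanari, ``Reconstruction on trees and spin
glass transition,'' {\it J. Stat. Phys.}, vol.~124, 2006.
\bibitem{MS06} A.~Montanari and G.~Semerjian, ``Rigorous inequalities between
length and time scales in glassy systems,'' {\it J. Stat. Phys.}, vol.~125,
2006.
\bibitem{Hol71} R.~Holley, ``Free energy in a Markovian model of a lattice spin
system,'' {\it Commun. Math. Phys.}, vol.~23, 1971.
\bibitem{Yau91} H.-T. Yau, ``Relative entropy and hydrodynamics of
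Ginzburg--Landau models,'' {\it Lett. Math. Phys.}, vol.~22, 1991.
\bibitem{Shr23} C.~Shriver, ``Free energy, Gibbs measures, and Glauber dynamics
for nearest-neighbor interactions,'' {\it Commun. Math. Phys.}, 2023.
\bibitem{LMRRW24} K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman, and D.~X.
Wu, ``Locally stationary distributions: A framework for analyzing slow-mixing
Markov chains,'' in {\it Proc. IEEE FOCS}, 2024.
\bibitem{BM01} D.~Burshtein and G.~Miller, ``Expander graph arguments for
message-passing algorithms,'' {\it IEEE Trans. Inf. Theory}, vol.~47, 2001.
\bibitem{PS07} H.~D. Pfister and I.~Sason, ``Accumulate-repeat-accumulate codes:
Capacity-achieving ensembles of systematic codes for the erasure channel with
bounded complexity,'' {\it IEEE Trans. Inf. Theory}, vol.~53, 2007.
\bibitem{RiU08} T.~Richardson and R.~Urbanke, {\it Modern Coding Theory}.
Cambridge University Press, 2008.
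\bibitem{CV08} Y.~Chen and A.~J.~H. Vinck, ``Wiretap channel with side
information,'' {\it IEEE Trans. Inf. Theory}, vol.~54, 2008.
\bibitem{Spi96} D.~A. Spielman, ``Linear-time encodable and decodable
error-correcting codes,'' {\it IEEE Trans. Inf. Theory}, vol.~42, 1996.
\bibitem{GI05} V.~Guruswami and P.~Indyk, ``Linear-time encodable/decodable
codes with near-optimal rate,'' {\it IEEE Trans. Inf. Theory}, vol.~51, 2005.
\bibitem{BCW03} R.~J. Barron, B.~Chen, and G.~W. Wornell, ``The duality between
information embedding and source coding with side information and some
applications,'' {\it IEEE Trans. Inf. Theory}, vol.~49, 2003.
\end{thebibliography}

\end{document}
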